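\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\argmin}{\mathrm{argmin}}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}
\newtheorem{fact}{Fact}

\title{Maximin tests for cones\\ and the factor $\sqrt2$ in the second moment method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A Gaussian mean is known to lie in a cone, and we want to test whether it is
zero. The signal size needed by the likelihood ratio test is known for every
closed convex cone, but that test can be far from optimal. We determine the
signal size needed by the best test, up to universal constants, for every
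closed cone and every error level $\delta\le1/3$. It is the point at which the
smallest second moment of a mixture likelihood ratio reaches $1/\delta$. This
follows from a converse to the second moment method: for an arbitrary set of
signals, if the method fails for all priors, then an explicit test succeeds
once the signals are multiplied by any constant larger than $\sqrt2$. The
constant $\sqrt2$ is optimal. The converse also holds for a fixed prior, for
polynomial tests of bounded degree, and for random shifts of an infinite
Gaussian sequence.
\end{abstract}

\section{Introduction}\label{sec.intro}

Many detection problems reduce to observing
\begin{equation}\label{model}
Y=\theta+g,\qquad g\sim N(0,I_d),
\end{equation}
and testing $\theta=0$ against $\theta\in\Theta$. Sign, order and shape
constraints lead to alternatives of the form
$\Theta=\{\theta\in K:\|\theta\|\ge\eps\}$, where $K$ is a cone. Finding the
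smallest detectable $\eps$ involves two tasks:
\begin{enumerate}
\item Find a prior on $\Theta$ under which $Y$ is hard to tell from noise.
\item Find a test that has power against every point of $\Theta$.
\end{enumerate}
These tasks are usually carried out separately for each $\Theta$. We show that
one convex minimization problem solves both, for every $\Theta$, up to a
universal factor in the signal size.

\paragraph{Testing against a cone.}
\citet{wei19} determined, up to constants, the testing radius of the likelihood
ratio test for every closed convex cone. They also gave a lower bound for all
tests. The two bounds agree for the orthant and the monotone cone, but not in
general, and they exhibited cones for which the likelihood ratio test is
suboptimal. This leaves open the minimax radius of a general cone.
Theorem~\ref{theo.cone} determines it, and does not need convexity.

\paragraph{The second moment method.}
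The standard lower bound controls the second moment of a mixture likelihood
ratio \citep{ingster03,baraud02}. The moment can be large because of rare
events, so its divergence does not imply that a good test exists. A gap of
$\sqrt2$ between the second moment bound and the performance of a test keeps
appearing. It does so for very sparse means \citep{ingster03}, and in limiting
regimes of matrix and tensor models \citep{banks18,perry20}.
Theorem~\ref{theo.main} shows that the gap between the best second moment bound
and the best test is never larger.

\paragraph{Random shifts.}
The same factor separates the $L^2$ threshold from the critical point for
log-correlated Gaussian multiplicative chaos \citep{kahane85}. For general
Gaussian fields, \citet{shamov16} identified subcritical chaos with absolutely
continuous random shifts. He showed that the covariance kernel then has all
polynomial moments after an equivalent change of measure.
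Theorem~\ref{theo.inf} gives exponential moments.

To our knowledge, these converses have not been stated before for general
signal sets or priors, with any universal constant.

\section{Aggregation for likelihood ratios}\label{sec.aggr}

Write $\PP_\theta$ and $\EE_\theta$ for probability and expectation in
(\ref{model}). The minimax risk is
\[
R(\Theta)=\inf_\phi\Big\{\EE_0\phi(Y)+\sup_{\theta\in\Theta}\EE_\theta(1-\phi(Y))\Big\},
\]
where $\phi$ ranges over measurable functions with values in $[0,1]$. Each
signal has the likelihood ratio
$L_\theta(y)=\exp(\ip{\theta}{y}-\|\theta\|^2/2)$, and a test has to combine
these. In this section $\Theta$ is nonempty and compact, and a prior is a Borel
probability measure on $\Theta$.

\subsection{Maximizing and averaging}

The likelihood ratio test uses $\sup_\theta L_\theta$. The Bayes test for a
prior $\pi$ uses $L_\pi=\int L_\theta\,d\pi$. The sum of its type I error and
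its average type II error is
\[
R(\pi)=\EE_0\min(1,L_\pi)\le R(\Theta).
\]
Let $M_k(\pi)=\int\theta^{\otimes k}d\pi$ be the moment tensors, with the
Euclidean norm of their entries. The second moment, or \emph{energy}, of $\pi$ is
\begin{equation}\label{eq.energy}
\En(\pi)=\EE_0L_\pi^2=\iint e^{\ip{\theta}{\theta'}}d\pi(\theta)\,d\pi(\theta')
=1+\sum_{k\ge1}\frac{\|M_k(\pi)\|^2}{k!}.
\end{equation}
For $D\in\{1,2,\ldots,\infty\}$ put
\[
\chi_D(\pi)=\sum_{k=1}^D\frac{\|M_k(\pi)\|^2}{k!},\qquad
\chi_D(\Theta)=\min_\pi\chi_D(\pi),\qquad \En(\Theta)=1+\chi_\infty(\Theta).
\]
The minimum exists because $\chi_D(\pi)$ is the double integral of a continuous
kernel. For finite $D$, the number $1+\chi_D(\pi)$ is the squared norm of the
low-degree likelihood ratio \citep{kunisky19}.

\subsection{Weights of minimal norm}

Let $\Phi(\theta)=(\theta^{\otimes k}/\sqrt{k!})_{1\le k\le D}$ and
$\Phi(\pi)=\int\Phi\,d\pi$. These are vectors in a Hilbert space, and
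$\chi_D(\pi)=\|\Phi(\pi)\|^2$. Given a nonempty, convex and weakly compact set
$\mathcal P$ of priors, choose
\begin{align}
\mbox{\bf Weights:}\quad \pi^*&\in\argmin_{\pi\in\mathcal P}\|\Phi(\pi)\|,
\qquad \chi:=\chi_D(\pi^*),\nonumber\\
p_k(z)&:=\frac1{k!}\int\Big(\sum_{j=1}^d\theta_jz_j\Big)^kd\pi^*(\theta),
\qquad z\in\mathbb C^d.\label{eq.weights}
\end{align}

\begin{fact}\label{fact.maximin}
For every $\pi\in\mathcal P$,
\[
\int\sum_{k=1}^Dp_k(\theta)\,d\pi(\theta)=\ip{\Phi(\pi)}{\Phi(\pi^*)}\ge\chi .
\]
In particular, if $\mathcal P$ contains all priors, then
$\sum_{k=1}^Dp_k(\theta)\ge\chi$ for every $\theta\in\Theta$.
\end{fact}

To see this, differentiate $\|(1-t)\Phi(\pi^*)+t\Phi(\pi)\|^2$ at $t=0$. The
fact is the classical property of equilibrium measures in potential theory. For
$D=1$ it underlies the maximin contrasts of \citet{abelson63} and the efficiency
robust tests of \citet{gastwirth66}. \citet{buhlmann14} use the same choice of
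convex weights to aggregate regression estimators.

\subsection{A test with imaginary noise}

Fact~\ref{fact.maximin} gives a function that is large at every signal. It has
to be converted into a statistic that is large with high probability. Fix $b>0$
and put $\tau^2=e^b$ and $\sigma^2=e^b-1$. With independent
$g_1,g_2\sim N(0,I_d)$, define
\begin{align}
\mbox{\bf Statistic:}\quad S(y)&:=\sum_{k=1}^D\frac{T_k(y)}{(2\tau^2)^k},\nonumber\\
\mbox{where } T_k(y)&:=\EE\,\big|p_k(y+\sigma g_1+i\tau g_2)\big|^2.\label{eq.stat}
\end{align}
The expectation is over $g_1$ and $g_2$, so $S$ is not randomized. For finite
$D$ it is a polynomial of degree at most $2D$.

The added noise has two roles. First, it makes the total noise
$g+\sigma g_1+i\tau g_2$ invariant under multiplication by $e^{i\varphi}$. Such
noise cannot decrease the logarithm of the modulus of a polynomial on average.
Second, averaging over $g_1$ makes $\log T_k$ Lipschitz, so that it stays close
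to its mean. For small $b$, the price is that the noise variance roughly
doubles. This is where $\sqrt2$ comes from.

The complex Gaussian norm of a polynomial is that of \citet{bargmann61}, and
subharmonicity is a familiar tool in complex hypercontractivity
\citep{janson83}. The inequality of \citet{carbery01} is the usual way to pass
from the mean of a polynomial to its typical size. It loses a factor $C^k$ in
degree $k$, and (\ref{eq.stat}) is designed to give the best value of $C$ for
testing.

\section{Energy and detectability}\label{sec.results}

We keep three settings in mind.

\medskip
\emph{Example 1: cones.} The signal lies in a closed cone $K\ne\{0\}$ and has
norm at least $\eps$.

\medskip
\emph{Example 2: symmetric classes.} The set $\Theta$ is finite. For $\theta'$
uniform on $\Theta$, the law of $\ip{\theta}{\theta'}$ is the same for all
$\theta\in\Theta$. This covers elevated means on the symmetric classes of
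\citet{addario10}, such as cliques and perfect matchings.

\medskip
\emph{Example 3: random signals.} The signal is drawn from a given prior,
possibly on $\RR^\NN$.

\subsection{A converse to the second moment method}

\begin{theo}\label{theo.main}
Let $\Theta\subset\RR^d$ be nonempty and compact. Then
\begin{equation}\label{eq.lower}
R(\Theta)\ge\frac1{1+\En(\Theta)} .
\end{equation}
Conversely, for all $b>0$ and $1\le D\le\infty$ with $\chi_D(\Theta)>0$,
\begin{equation}\label{eq.upper}
R\big(\{s\theta:\ \theta\in\Theta,\ s\ge\sqrt2\,e^{2b}\}\big)
\le 2\big(b^2\chi_D(\Theta)\big)^{-a},\qquad a=\frac{b^2}{2+b^2}.
\end{equation}
The test that rejects when $S(Y)\ge\chi\,(b^2\chi)^a$, with $\mathcal P$ the
set of all priors, satisfies this bound.
\end{theo}

All proofs are in the Appendix. Inequality (\ref{eq.lower}) is the usual second
moment bound, and the new part is (\ref{eq.upper}). For a sequence of compact
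sets $\Theta_n\subset\RR^{d_n}$, define the thresholds
\[
s_2=\inf\{s>0:\En(s\Theta_n)\to\infty\},\qquad
s_{\rm det}=\inf\{s>0:R(s\Theta_n)\to0\}.
\]

\begin{coro}\label{coro.sharp}
For every such sequence, $s_2\le s_{\rm det}\le\sqrt2\,s_2$. There is a sequence
with $s_2=1$ and $s_{\rm det}=\sqrt2$.
\end{coro}

\subsection{The testing radius of a cone}

\emph{Example 1: cones (continued).} Let $U$ be the set of unit vectors in $K$.
The minimax testing radius is
\[
\eps^*(K,\delta)=\inf\big\{\eps>0:\ R(\{\theta\in K:\|\theta\|\ge\eps\})\le\delta\big\}.
\]

\emph{Definition.} The energy radius of $K$ is
\[
\rho(K,\delta)=\sup\Big\{r>0:\ \min_\pi\iint e^{r^2\ip{u}{u'}}d\pi(u)\,d\pi(u')\le\frac1\delta\Big\},
\]
where $\pi$ ranges over the probability measures on $U$.

\begin{theo}\label{theo.cone}
For every $d$, every closed cone $K\ne\{0\}$ in $\RR^d$ and every
$0<\delta\le1/3$,
\[
\frac1{\sqrt2}\,\rho(K,\delta)\;\le\;\eps^*(K,\delta)\;\le\;24\,\rho(K,\delta).
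\]
\end{theo}

If $K$ is convex and the null hypothesis is a subspace $V\subsetneq K$, the
theorem applies to $K\cap V^\perp$ after projecting $Y$ onto $V^\perp$. This
covers tests of constancy against monotonicity and of linearity against
convexity.

The energy is increasing in the inner products. We therefore obtain a
comparison principle for testing, in the spirit of Slepian's inequality.

\begin{coro}\label{coro.compare}
Let $K,K'$ be nonzero closed cones, in any dimensions, with sets of unit vectors
$U,U'$. Suppose that $f:U\to U'$ is onto and
$\ip{f(u)}{f(v)}\ge\ip{u}{v}$ for all $u,v\in U$. Then
$\eps^*(K',\delta)\le34\,\eps^*(K,\delta)$ for all $0<\delta\le1/3$.
\end{coro}

\subsection{Symmetric classes and random signals}

\emph{Example 2: symmetric classes (continued).} Let $\pi_0$ be uniform on
$\Theta$. Then $\ip{\Phi(\theta)}{\Phi(\pi_0)}$ does not depend on $\theta$, so
it equals $\|\Phi(\pi_0)\|^2$. By the Cauchy--Schwarz inequality, $\pi_0$
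minimizes $\chi_D$ for every $D$, and no optimization is needed.

Suppose that the signal equals $\mu$ on an unknown member of a symmetric class
of sets of equal size, and zero elsewhere. Let $N$ be the size of the
intersection of two independent uniform members. Apply
Theorem~\ref{theo.cone} to the union of the corresponding rays. Up to its
constants, the critical value of $\mu$ is the solution of
\[
\EE\,e^{\mu^2N}=1/\delta .
\]
Thus the second moment bound of \citet{addario10} has the right order for every
symmetric class.

Finite $D$ gives a further consequence. If $\chi_D(\pi_0)\to\infty$ along a
sequence of symmetric problems, then a polynomial of degree at most $2D$ yields
a test with vanishing errors at any fixed multiple $s>\sqrt2$ of the signal.
Divergence of the low-degree norm is commonly read as evidence that such a test
exists \citep{kunisky19}. In these models it proves existence, at the larger
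signal size.

\medskip
\emph{Example 3: random signals (continued).} A given prior can have large
energy because of a small set of signals, so we allow conditioning. Write
$\pi_s$ for the law of $s\theta$ when $\theta\sim\pi$.

\begin{theo}\label{theo.bayes}
Let $\pi$ be a compactly supported prior on $\RR^d$ and let $0<\beta<1$. Let
$\chi$ be the minimum of $\chi_\infty(\nu)$ over the probability measures
$\nu\le\pi/\beta$. Then $R(\pi)\ge\beta/(2+\chi)$. If $\chi>0$, $b>0$ and
$s\ge\sqrt2\,e^{2b}$, then
\[
R(\pi_s)\le\beta+2(b^2\chi)^{-b^2/(2+b^2)}.
\]
\end{theo}

These bounds do not involve the dimension, and they pass to infinite sequences.
Let $\gamma$ be the law of an i.i.d.\ standard Gaussian sequence $g$. For a
finite measure $\nu$ on $\RR^\NN$ put
\[
\En_n(\nu)=\iint\exp\Big(\sum_{j\le n}\theta_j\theta_j'\Big)d\nu(\theta)\,d\nu(\theta'),
\qquad \En(\nu)=\sup_n\En_n(\nu).
\]

\begin{theo}\label{theo.inf}
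Let $\theta$ have law $\pi$ on $\RR^\NN$ and be independent of $g$. Let
$s>\sqrt2$.
\begin{description}
\item[(i)] If the law of $s\theta+g$ is not singular with respect to $\gamma$,
there is a set $A$ with $\pi(A)>0$ and $\En(\pi|_A)<\infty$.
\item[(ii)] If that law is absolutely continuous with respect to $\gamma$,
there is a probability measure $\nu$ equivalent to $\pi$ with $\En(\nu)<\infty$.
\end{description}
\end{theo}

The opposite direction is classical. Finite energy makes the likelihood ratios
an $L^2$-bounded martingale. So the conclusions of (i) and (ii) imply,
respectively, that the law of $\theta+g$ is not singular and that it is
absolutely continuous. Energy therefore characterizes absolutely continuous
random shifts up to a factor $\sqrt2$ in their size.

\subsection{A worked example}

We show how to evaluate $\rho$ without designing a test. Consider the convex
cone
\[
K=\{(t,x)\in\RR\times\RR^n:\|x\|_1\le\lambda t\},\qquad
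\sqrt{\log n}\le\lambda\le n^{1/4},
\]
for large $n$ and $\delta=1/3$. Below, $C$ denotes universal constants.

Suppose that a random unit vector $(t,x)\in K$, multiplied by $r$, has energy at
most $3$. The term $k=1$ of (\ref{eq.energy}) gives $\EE t\le\sqrt2/r$. For even
$k$, the diagonal entries of the $k$th moment tensor give
\[
\frac{r^{2k}}{k!}\cdot\frac{(\EE\|x\|_k^k)^2}{n}\le2 .
\]
Taking $k=2\lceil\log n\rceil$ yields $\EE\|x\|_\infty\le C\sqrt{\log n}/r$.
Now take expectations in $1\le t+(\lambda t\|x\|_\infty)^{1/2}$. The
Cauchy--Schwarz inequality gives $r^2\le C\lambda\sqrt{\log n}$.

For the other direction, let $m=\lceil\lambda/\sqrt{\log n}\rceil$ and take $m$
disjoint blocks of $\ell=\lfloor n/m\rfloor$ coordinates. Let $x$ have one entry
$m^{-1/2}$ in each block, at independent uniform positions. Normalize
$(\sqrt m/\lambda,x)\in K$ to unit length. At radius $r$, the energy is at most
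\[
\exp\big(r^2m/\lambda^2+m\,e^{r^2/m}/\ell\big).
\]
For $r^2=\lambda\sqrt{\log n}/4$ this is at most $\exp(1/2+o(1))<3$. Hence
$\eps^*(K,1/3)^2\asymp\lambda\sqrt{\log n}$, in line with known rates for
$\ell_1$-bodies \citep{baraud02}. The calculation uses both degree $1$ and a
degree of order $\log n$.

\section{Conclusions}

For Gaussian mean testing with a simple null, the second moment method with an
optimized prior always finds the detection threshold to within $\sqrt2$. The
minimizing prior also supplies the test. As a result, the minimax testing radius
of every closed cone is given, up to universal constants, by a quantity that
involves only pairwise inner products.

The answer is variational, and evaluating it for a particular cone can still
take work. We make no claim that the test is computationally efficient in
general. We also do not treat null hypotheses that are general cones, or the
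endpoint $s=\sqrt2$ in Theorem~\ref{theo.inf}.

\section*{Appendix}

We use the Gaussian concentration inequality
\citep[Theorem 5.6]{boucheron13}: if $f$ is $\Lambda$-Lipschitz with
$\Lambda>0$, and $g\sim N(0,I_d)$, then
\begin{equation}\label{eq.conc}
\PP\big(f(g)\le\EE f(g)-\Lambda t\big)\le e^{-t^2/2},\qquad t>0.
\end{equation}

\begin{lemm}\label{lemm.poly}
The functions $T_k$ in (\ref{eq.stat}) have the following properties.
\begin{description}
\item[(a)] $\EE_0T_k(Y)=(2\tau^2)^k\|M_k(\pi^*)\|^2/k!$.
\item[(b)] If $\theta\in\RR^d$ and $p_k(\theta)\ne0$, then for all $t>0$,
\[
\PP_\theta\Big(T_k(Y)\le p_k(\theta)^2e^{-2t\sqrt k/\sigma}\Big)\le e^{-t^2/2}.
\]
\end{description}
\end{lemm}

\noindent{\it Proof of Lemma~\ref{lemm.poly}:}
Put $Z=g+\sigma g_1+i\tau g_2$. Since $1+\sigma^2=\tau^2$, its real and
imaginary parts are independent $N(0,\tau^2I_d)$ vectors. In particular,
$e^{i\varphi}Z$ has the same law as $Z$ for each real $\varphi$.

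(a) For $u,v\in\RR^d$, the variables $\xi=\sum_ju_jZ_j$ and $\eta=\sum_jv_jZ_j$
satisfy $\EE\xi^2=\EE\eta^2=0$ and $\EE\xi\bar\eta=2\tau^2\ip{u}{v}$. Hence
\[
\EE\exp(z\xi+w\bar\eta)=\exp\big(2\tau^2zw\ip{u}{v}\big),\qquad z,w\in\mathbb C .
\]
Comparing coefficients gives $\EE\,\xi^k\bar\eta^k=k!\,(2\tau^2\ip{u}{v})^k$.
Integrate over $u$ and $v$ with respect to $\pi^*$ and divide by $(k!)^2$. The
left side becomes $\EE|p_k(Z)|^2=\EE_0T_k(Y)$, which proves (a).

(b) We first show that $\log T_k$ is Lipschitz. Let
$q_y(u,v)=p_k(y+\sigma u+i\tau v)$. Then $T_k(y)=\|q_y\|_2^2$, where the norm is
that of $L^2$ of the standard Gaussian measure in $(u,v)$. It is positive
because $p_k$ is not the zero polynomial.

Every polynomial $q$ of degree at most $k$ satisfies
$\|\nabla q\|_2^2\le k\|q\|_2^2$. Indeed, if $q=\sum_\alpha c_\alpha h_\alpha$
in the orthonormal Hermite basis, then
$\|\nabla q\|_2^2=\sum_\alpha|\alpha||c_\alpha|^2$. Since
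$\nabla_yq_y=\sigma^{-1}\nabla_uq_y$, the Cauchy--Schwarz inequality gives
\[
\|\nabla T_k(y)\|\le\frac2\sigma\,\|q_y\|_2\,\|\nabla_uq_y\|_2
\le\frac{2\sqrt k}\sigma\,T_k(y).
\]
So $\log T_k$ is $(2\sqrt k/\sigma)$-Lipschitz.

Next we bound its mean. For fixed $Z$, Jensen's formula for the polynomial
$w\mapsto p_k(\theta+wZ)$ gives
\[
\frac1{2\pi}\int_0^{2\pi}\log|p_k(\theta+e^{i\varphi}Z)|^2\,d\varphi\ge\log p_k(\theta)^2 .
\]
The positive part of the integrand is integrable in $(\varphi,Z)$, so we may
take expectations and exchange the integrals. By the invariance of $Z$, this
yields $\EE\log|p_k(\theta+Z)|^2\ge\log p_k(\theta)^2$. Under $\PP_\theta$ we
have $T_k(Y)=\EE[\,|p_k(\theta+Z)|^2\mid g\,]$. Concavity of the logarithm
therefore gives
\[
\EE_\theta\log T_k(Y)\ge\EE\log|p_k(\theta+Z)|^2\ge\log p_k(\theta)^2 .
\]
Now apply (\ref{eq.conc}) to $g\mapsto\log T_k(\theta+g)$.\hfill$\Box$

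\begin{lemm}\label{lemm.test}
Let $\pi^*$, $\chi$ and $S$ be as in (\ref{eq.weights}) and (\ref{eq.stat}).
Put $x=b^2\chi$ and $a=b^2/(2+b^2)$, and suppose that $x>0$. Then
$\PP_0(S\ge\chi x^a)\le x^{-a}$. Moreover, if $\sum_{k=1}^Dp_k(\theta)\ge\chi$
and $s\ge\sqrt2\,e^{2b}$, then $\PP_{s\theta}(S<\chi x^a)\le x^{-a}$.
\end{lemm}

\noindent{\it Proof of Lemma~\ref{lemm.test}:}
We may assume that $x>1$. Lemma~\ref{lemm.poly}(a) gives $\EE_0S=\chi$, so the
first claim is Markov's inequality.

The numbers $(e^b-1)e^{-bk}$, $k\ge1$, sum to one. Hence there is $k\le D$,
depending on $\theta$, with
\[
p_k(\theta)\ge\chi(e^b-1)e^{-bk}\ge\chi\,b\,e^{-bk}.
\]
Since $p_k$ is homogeneous of degree $k$,
\[
\frac{p_k(s\theta)^2}{(2\tau^2)^k}\ge
\frac{(2e^{4b})^k\,\chi^2b^2e^{-2bk}}{(2e^b)^k}=\chi\,x\,e^{bk}.
\]
Also $\sigma^2\ge b$, so that
\[
2t\sqrt k/\sigma\le2t\sqrt{k/b}\le bk+t^2/b^2 .
\]
All terms of $S$ are nonnegative. By Lemma~\ref{lemm.poly}(b), applied at
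$s\theta$ for this one value of $k$, we have $S\ge\chi\,x\,e^{-t^2/b^2}$ with
$\PP_{s\theta}$-probability at least $1-e^{-t^2/2}$.

Choose $t^2=2a\log x$. Then $e^{-t^2/2}=x^{-a}$ and
$x\,e^{-t^2/b^2}=x^{1-2a/b^2}=x^a$.\hfill$\Box$

\bigskip\noindent{\it Proof of Theorem~\ref{theo.main}:}
For any prior $\pi$, Jensen's inequality under the probability measure
$L_\pi\,d\PP_0$ gives
\begin{equation}\label{eq.bayeslower}
R(\pi)\ge\EE_0\frac{L_\pi}{1+L_\pi}\ge\frac1{1+\EE_0L_\pi^2}=\frac1{1+\En(\pi)}.
\end{equation}
This proves (\ref{eq.lower}). For (\ref{eq.upper}), let $\mathcal P$ be the set
of all priors. By Fact~\ref{fact.maximin}, every $\theta\in\Theta$ satisfies the
condition of Lemma~\ref{lemm.test}.\hfill$\Box$

\bigskip\noindent{\it Proof of Corollary~\ref{coro.sharp}:}
If $R(s\Theta_n)\to0$, then $\En(s\Theta_n)\to\infty$ by (\ref{eq.lower}). If
$\En(s\Theta_n)\to\infty$, then $R(\sqrt2e^{2b}s\Theta_n)\to0$ for every $b>0$
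by (\ref{eq.upper}). This gives the two inequalities.

For sharpness we use the classical example of one nonzero coordinate,
$\Theta_n=\{\sqrt{\log n}\,e_j:1\le j\le n\}$. By Example 2, the uniform prior
has the least energy. So $\En(s\Theta_n)=1+(n^{s^2}-1)/n$ and $s_2=1$.

Let $s<\sqrt2$ and choose $q\in(1,2]$ with $s^2q<2$. Under $\PP_0$, the
likelihood ratio $L$ of the uniform prior on $s\Theta_n$ is the average of $n$
independent nonnegative variables with mean $1$ and $q$th moment
$n^{s^2q(q-1)/2}$. For independent centered variables,
$\EE|\sum_jX_j|^q\le2\sum_j\EE|X_j|^q$ \citep{bahr65}. Therefore
\[
\EE_0|L-1|^q\le2^{q+1}\,n^{(q-1)(s^2q/2-1)}\to0 .
\]
It follows that $R(s\Theta_n)\to1$. Hence $s_{\rm det}=\sqrt2$.\hfill$\Box$

\bigskip\noindent{\it Proof of Theorem~\ref{theo.cone}:}
Write $E(r)=\En(rU)$ and $\rho=\rho(K,\delta)$. By (\ref{eq.energy}), $E$ is
nondecreasing. The matrix $M_2$ of a prior on $U$ has trace one, so
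$1+r^4/(2d)\le E(r)\le e^{r^2}$. Thus $0<\rho<\infty$. Jensen's inequality,
applied to each prior, gives
\begin{equation}\label{eq.power}
E(cr)\ge E(r)^{c^2},\qquad c\ge1 .
\end{equation}

If $\eps<\rho/\sqrt2$, then $E(\eps)\le E(\sqrt2\eps)^{1/2}\le\delta^{-1/2}$.
The alternative contains $\eps U$. By (\ref{eq.lower}), its risk is at least
$1/(1+\delta^{-1/2})$. This exceeds $\delta$, because $\delta+\sqrt\delta<1$
for $\delta\le1/3$. Hence $\eps^*\ge\rho/\sqrt2$.

If $r>\rho$, then (\ref{eq.power}) gives
\[
E(\sqrt5\,r)\ge\delta^{-5}\ge9\delta^{-3}\ge1+8\delta^{-3}.
\]
Apply (\ref{eq.upper}) to $\Theta=\sqrt5\,rU$ with $b=1$ and $D=\infty$. The
risk against all $\theta\in K$ with $\|\theta\|\ge\sqrt{10}\,e^2r$ is at most
$2(8\delta^{-3})^{-1/3}=\delta$. Let $r$ decrease to $\rho$, and note that
$\sqrt{10}\,e^2<24$.\hfill$\Box$

\bigskip\noindent{\it Proof of Corollary~\ref{coro.compare}:}
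Every finitely supported prior on $U'$ is the image under $f$ of a finitely
supported prior on $U$, whose energy at each radius is no larger. Finitely
supported priors are weakly dense, so $\En(rU')\ge\En(rU)$ for all $r$. Thus
$\rho(K',\delta)\le\rho(K,\delta)$. Now use Theorem~\ref{theo.cone} and
$24\sqrt2<34$.\hfill$\Box$

\bigskip\noindent{\it Proof of Theorem~\ref{theo.bayes}:}
The set $\mathcal P$ of probability measures $\nu\le\pi/\beta$ is convex and
weakly compact. Let $\pi^*$ be as in (\ref{eq.weights}), with $D=\infty$. Since
$L_\pi\ge\beta L_{\pi^*}$, we have $R(\pi)\ge\beta R(\pi^*)$. The lower bound
follows from (\ref{eq.bayeslower}).

Let $B=\{\theta:\sum_kp_k(\theta)<\chi\}$. If $\pi(B)\ge\beta$, then
$\pi(\cdot\mid B)$ belongs to $\mathcal P$ and contradicts
Fact~\ref{fact.maximin}. So $\pi(B)<\beta$. Lemma~\ref{lemm.test} applies to all
signals outside $B$, which gives the upper bound.\hfill$\Box$

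\bigskip\noindent{\it Proof of Theorem~\ref{theo.inf}:}
(i) Let $1-r<1$ be the total variation distance between $\gamma$ and the law of
$s\theta+g$. Choose a product $Q$ of compact intervals with $\pi(Q)>1-r/2$, and
put $\mu=\pi(\cdot\mid Q)$. For $\theta\sim\mu$, the corresponding distance is
at most $1-r/2$. Hence the testing problem based on the first $n$ coordinates
has Bayes risk at least $r/2$, for every $n$.

Write $s=\sqrt2e^{2b}$ and apply Theorem~\ref{theo.bayes} to these coordinates,
with $\beta=r/4$. Its upper bound forces $\chi\le b^{-2}(8/r)^{1/a}$. So there
are probability densities $0\le h_n\le4/r$ with respect to $\mu$ such that
$\En_n(h_n\mu)\le C$, where $C$ does not depend on $n$. Deleting coordinates
decreases the norm of every moment tensor. By (\ref{eq.energy}), therefore,
$\En_m(h_n\mu)\le C$ for all $m\le n$.

A subsequence of $(h_n)$ converges weakly in $L^2(\mu)$ to a probability density
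$h$. For fixed $m$, the kernel defining $\En_m$ is bounded on $Q\times Q$, so it
defines a compact operator on $L^2(\mu)$. Thus
$\En_m(h_n\mu)\to\En_m(h\mu)$ along the subsequence, and $\En(h\mu)\le C$.

The set $A=Q\cap\{h\ge1/2\}$ has positive measure, and $\pi|_A\le2h\mu$. The
kernel is positive, so $\En(\pi|_A)\le4C$.

(ii) Absolute continuity is preserved when $\pi$ is conditioned on a set of
positive measure. By (i), every such set contains a set $A$ of positive measure
with $\En(\pi|_A)<\infty$. A maximal disjoint family of these sets is countable,
say $A_1,A_2,\ldots$, and covers $\pi$-almost all of $\RR^\NN$.

Choose $c_j>0$ with $\sum_jc_j\pi(A_j)=1$ and
$\sum_jc_j\En(\pi|_{A_j})^{1/2}<\infty$. Then $\nu=\sum_jc_j\pi|_{A_j}$ is
equivalent to $\pi$. The quantity $\En_n(\nu)^{1/2}$ is the $L^2(\gamma)$ norm
of the mixture likelihood ratio of the first $n$ coordinates. The triangle
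inequality gives
$\En(\nu)^{1/2}\le\sum_jc_j\En(\pi|_{A_j})^{1/2}<\infty$.\hfill$\Box$

\end{document}
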